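\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\makeatletter
\renewcommand{\subsubsection}{\@startsection{subsubsection}{3}{0pt}{-12pt}{-5pt}{\normalsize\bf}}
\makeatother

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\poly}{\mathsf{poly}}
\newcommand{\aff}{\mathsf{aff}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\spn}{\mathrm{span}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\eps}{\epsilon}

\title{Noisy populations with unknown noise:\\ learning mixtures of Hamming balls in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A mixture of Hamming balls, in the sense of Kearns et al.~\cite{KMR94}, is a population of $k$ binary strings of length $n$ seen through noise. A sample is a random member of the population with its bits flipped independently, and each member has its own flip probability. Noisy population recovery is the case of one known flip probability $(1-\mu)/2$. De, Saks and Tang~\cite{DST16} solved that case in time bounded by a polynomial of degree $\tilde O(1/\mu^4)$.

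We show that every mixture of $k$ Hamming balls can be learned to total variation distance $\eps$ in time $\poly(n,k,1/\eps)$. The flip probabilities are unknown and arbitrary, and the degree of the polynomial is an absolute constant. If they are bounded away from $1/2$, we also find, in polynomial time, a list containing every heavy string of the population. In contrast, when the unknown noise varies with the coordinate, as in the model of Lovett and Zhang~\cite{LZ17}, the problem is as hard as detecting sparse noisy parities.

The algorithm constructs a subspace of polynomial dimension that nearly contains the \emph{square root} of every heavy component. It does so one coordinate at a time, using the distribution learned so far to locate the components.
\end{abstract}

\section{Introduction}

\subsection{Background and Our Results}

Mixtures of Hamming balls are among the first classes studied in the computational theory of distribution learning~\cite{KMR94}. Such a mixture is specified by centers $x_1,\dots,x_k\in\{-1,1\}^n$, correlations $\mu_1,\dots,\mu_k\in[0,1]$, and weights $w_1,\dots,w_k\ge0$ that sum to $1$. A sample is produced in two steps:
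\begin{itemize}
\item Pick $j$ with probability $w_j$.
\item Negate the bits of $x_j$ independently, each with probability $(1-\mu_j)/2$.
\end{itemize}
We call the resulting distribution a \emph{$k$-mixture}. The learner knows $n$ and $k$, sees independent samples, and must approximate the distribution. Kearns et al.\ gave an algorithm exponential in $k$ when all the $\mu_j$ are equal, and a weak approximation in general.

The case of a common, known correlation $\mu$ was later studied as \emph{noisy population recovery}, following Dvir et al.~\cite{DRWY12}. There the aim is to estimate the weight of each center to within $\eps$. For fixed $\mu>0$, Wigderson and Yehudayoff~\cite{WY12} reduced the dependence on $k$ to $k^{O(\log k)}$, and Lovett and Zhang~\cite{LZ15} reduced it to $k^{O(\log\log k)}$. De, Saks and Tang~\cite{DST16}, using work of Moitra and Saks~\cite{MS13}, obtained time $\poly((k/\eps)^{\tilde O(1/\mu^4)},n)$. Without a bound on $k$, the sample complexity is $\exp(\Theta(n^{1/3}))$ for fixed $\mu\in(0,1)$ and small fixed $\eps$~\cite{DOS20,PSW17}.

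Two restrictions remain in these results. First, the running time is polynomial only for constant $\mu$. Second, all members of the population must be equally noisy, at a known level. Lovett and Zhang~\cite{LZ17} gave a quasi-polynomial algorithm for unknown noise that varies with the coordinate, but it too is shared by all members. For the original problem of Kearns et al., the best bound we know of is the one for arbitrary mixtures of product distributions. This is $(n/\eps)^{O(k^2)}$, due to Chen and Moitra~\cite{CM19}, who improved on Feldman, O'Donnell and Servedio~\cite{FOS08}.

Our main theorem removes both restrictions.

\begin{theorem}\label{thm:main}
There is an algorithm that, given $\eps\in(0,1/2)$ and samples from an arbitrary $k$-mixture $p$ on $\{-1,1\}^n$, runs in time $\poly(n,k,1/\eps)$ and outputs a distribution $\hat p$ such that $\dtv(p,\hat p)\le\eps$ with probability at least $9/10$. The distribution $\hat p$ can be evaluated and sampled in polynomial time. The same statement holds with $\mathrm{KL}(p\,\|\,\hat p)$ in place of $\dtv(p,\hat p)$.
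\end{theorem}

No separation between centers, lower bound on weights, or bound on the noise is assumed. The degree of the polynomial is a large absolute constant, which we have not tried to optimize.

A theorem of this strength cannot promise estimates of the weights. If $2^n\le k$, one ball with correlation $1/2$ is also a mixture of $2^n$ noiseless strings, so the weights are not even determined by $p$. When $\mu$ is common and known they are determined, but the exponent has to grow as $\mu\to0$: the even and the odd strings of length $1+\log_2 k$ give distributions at distance $\mu^{1+\log_2k}$. What can be recovered under unknown noise is a list of candidates that includes the true strings.

\begin{theorem}\label{thm:list}
Given $\mu\in(0,1]$, $\eps\in(0,1/2)$ and samples from a $k$-mixture $p$, one can do the following in time $(nk/(\eps\mu))^{O(1/\mu^2)}$, with probability at least $9/10$.
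\begin{itemize}
\item Output a list of strings that contains $x_j$ whenever $w_j\ge\eps$ and $\mu_j\ge\mu$.
\item If every $\mu_j$ is at least $\mu$, output an explicit mixture of Hamming balls within total variation distance $\eps$ of $p$. This mixture may have more than $k$ components.
\end{itemize}
\end{theorem}

It matters that the unknown noise is attached to the members. In the model of~\cite{LZ17}, a string is drawn from a distribution supported on $k$ points and bit $i$ is flipped with an unknown probability $(1-\mu^{(i)})/2$. A short reduction, in the spirit of the hardness argument of~\cite{FOS08}, indicates that this model has no polynomial time algorithm.

\begin{proposition}\label{prop:hard}
Suppose that the total variation guarantee of Theorem~\ref{thm:main} can be achieved in the model of~\cite{LZ17} when all $\mu^{(i)}\in\{1/2,1\}$. Then samples from $2^{-n}(1+\frac12\prod_{i\in S}z_i)$, for an unknown set $S$ with $1\le|S|\le t$, can be distinguished from uniform samples in time $\poly(n,2^t)$.
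\end{proposition}

This is the detection problem for sparse noisy parities. For $t\le\log n$, the known algorithms take time $n^{\Omega(t)}$; see~\cite{Val15}.

The closest results to ours concern mixtures of Gaussians with identity covariance. Liu and Li~\cite{LL22} introduced the estimation of large moment tensors through a sequence of small subspaces. Diakonikolas and Kane~\cite{DK24} used this idea for polynomial time density estimation when the means lie in a ball of radius $O(\sqrt{\log k})$. Very recently, Do and Dao~\cite{DD26} obtained polynomial time for arbitrary means. These theorems assume a common known covariance, and we know of no reduction from our problem to theirs. In particular, a Gaussian observation can be divided into two independent observations without losing information, and a noisy bit cannot. We do use the idea of successive subspaces, and we credit other borrowed ideas where they appear.

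\subsection{Preliminaries}

Write $\Omega_n=\{-1,1\}^n$. The Hamming ball with center $x$ and correlation $\mu$ is the distribution
\[
P_{x,\mu}(y)=\prod_{i=1}^n\frac{1+\mu x_iy_i}{2}.
\]
Each of its bits has variance $v=1-\mu^2$, and we set $\gamma=\sqrt v$. For the $j$th component of a mixture we write $P_j=P_{x_j,\mu_j}$ and $v_j=1-\mu_j^2$. The marginal of a $k$-mixture on any set of coordinates is a $k$-mixture with the same weights and correlations.

Unless another measure is named, functions on $\Omega_n$ carry the inner product $\langle f,g\rangle=\sum_yf(y)g(y)$, and $\|\cdot\|$ and $\dist$ refer to it. We use $|\cdot|$ for the Euclidean norm of a vector and $\|\cdot\|$ for the operator norm of a matrix. The square root of a distribution is a unit vector. The \emph{affinity} of two distributions is $\aff(P,Q)=\langle\sqrt P,\sqrt Q\rangle$. We will need the following facts:
\begin{gather}
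\aff(P_{x,\mu},P_{c,\mu})=\gamma^{d_H(x,c)},\label{eq:aff}\\
\big\|\sqrt{P_{x,\mu}}-\sqrt{P_{x,\mu'}}\big\|^2\le\|P_{x,\mu}-P_{x,\mu'}\|_1\le n|\mu-\mu'|,\label{eq:grid}\\
\aff\Big(\sum_jw_jP_j,\sum_jw_jQ_j\Big)\ge\sum_jw_j\,\aff(P_j,Q_j).\label{eq:concave}
\end{gather}
The first is a direct computation, the second follows by coupling the bits, and the third is Cauchy--Schwarz.

Running times count operations on real numbers. We allow elementary functions, biased coins, and the diagonalization of a symmetric matrix at polynomial cost. We do not track bit precision.

\subsubsection{Chains}
The subspaces we construct are described by tensor trains~\cite{Ose11}, also known as matrix product states.

\begin{definition}
A \emph{chain} is a function $u:\Omega_n\to\R^{r_n}$ presented in the form
\[
u(y)=A_n(y_n)\cdots A_1(y_1),
\]
where $A_i(1)$ and $A_i(-1)$ are $r_i\times r_{i-1}$ matrices and $r_0=1$. Its \emph{width} is $\max_ir_i$. Its \emph{span}, $\spn(u)$, is the span of its $r_n$ coordinate functions.
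\end{definition}

Product functions such as $\sqrt{P_{x,\mu}}$ are chains of width $1$. The following standard operations take time polynomial in $n$ and the widths.
\begin{itemize}
\item The matrix $\sum_yu(y)u'(y)^T$ is computed by the recursion $G_i=\sum_bA_i(b)G_{i-1}A_i'(b)^T$. Hence we can make the coordinates of $u$ orthonormal, by changing $A_n$ alone. We can also compute the distance from a product function to $\spn(u)$.
\item A sum of spans is the span of a chain, and the widths add. A tensor product of spans on consecutive blocks of coordinates is the span of a chain, and the widths multiply.
\item If $\hat p=u^TXu$ is a distribution, its marginals on prefixes are computed by the recursion $X_n=X$, $X_{i-1}=\sum_bA_i(b)^TX_iA_i(b)$. Hence we can compute $\hat p(y_i\mid y_{<i})$ and sample from $\hat p$.
\end{itemize}

\subsubsection{Fitting a mixture by likelihood}
The next lemma is a form of the greedy likelihood method of Li and Barron~\cite{LB99}. Its proof is in Appendix~\ref{app:fit}.

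\begin{lemma}\label{lem:fit}
Let $\mathcal G$ be one of the following families of distributions on $\Omega_n$:
\begin{enumerate}
\item[(a)] all $f^2$, where $f$ is a unit vector in the span of a given chain of width $D$, and this span contains the constants;
\item[(b)] a given list of $D$ Hamming balls that includes the uniform distribution.
\end{enumerate}
Given $\eta,\kappa\in(0,1]$ and samples from any distribution $p$, we can find a strictly positive $\hat p\in\mathrm{conv}\,\mathcal G$ in time $\poly(n,D,1/\eta,\log(2/\kappa))$. In case (a) it has the form $u^TXu$ for a chain $u$. With probability at least $1-\kappa$:
\begin{enumerate}
\item[(i)] $\E_p[g/\hat p]\le1+\eta$ for every $g\in\mathrm{conv}\,\mathcal G$;
\item[(ii)] if $\aff(p,g)\ge1-\eta$ for some $g\in\mathrm{conv}\,\mathcal G$, then $\dtv(p,\hat p)\le2\sqrt\eta$.
\end{enumerate}
\end{lemma}

\section{Proof Overview}

The algorithms of~\cite{LZ15,DST16} isolate one string of the population. They attenuate the strings at distance more than about $\mu^{-2}\log k$ from it, and cancel the remaining ones with a polynomial. This uses the exact value of $\mu$, and its cost necessarily grows as $\mu\to0$. We do not isolate anything. We look for one subspace that serves all the heavy components together.

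\begin{theorem}\label{thm:span}
Given $\tau,\delta\in(0,1/16]$ and samples from a $k$-mixture, we can construct a chain $u$ in time $\poly(n,k,1/\tau,1/\delta)$ such that, with probability at least $0.99$,
\[
\dist\big(\sqrt{P_j},\spn(u)\big)\le\delta\qquad\text{for every $j$ with }w_j\ge\tau .
\]
\end{theorem}

We approximate $\sqrt{P_j}$ rather than $P_j$ because squares are nonnegative. This lets us fit the final hypothesis by likelihood, with an error that does not grow with the dimension of the subspace. (Squared tensor trains have been used as densities before; see~\cite{CD22}.) Thus Theorem~\ref{thm:main} follows quickly from Theorem~\ref{thm:span} and Lemma~\ref{lem:fit}.

To prove Theorem~\ref{thm:span}, fix a heavy component $P_{x,\mu}$, which we call the \emph{target}. We may assume that $\mu$ is known, since we can try all values in a fine grid. We first treat mixtures in which the other components have nearly the same noise as the target.

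\begin{definition}
Let $0<\mu<1$ and $0\le s\le1/2$. A $k$-mixture is \emph{$(\mu,s,\xi)$-homogeneous} if the components with $|v_j-v|>sv$ have total weight at most $\xi$.
\end{definition}

Suppose that we also have a rough center, meaning a string $c$ for which $P_{c,\mu}$ has inverse polynomial affinity with the target. For small $\mu$, (\ref{eq:aff}) shows that this is the same scale $\mu^{-2}\log k$ as above.

\begin{lemma}\label{lem:local}
There are an absolute constant $C$ and an algorithm with the following properties. Its input consists of $k,\mu,s$, numbers $\tau,\beta,\delta,\kappa\in(0,1/2]$, a string $c\in\Omega_n$, and samples from a distribution $p$. It outputs a chain $u$ in time
\[
\poly\big(n,k,1/\tau,1/\beta,1/\delta,e^{ns^2v},\log(1/\kappa)\big).
\]
Suppose that $p$ is a $(\mu,s,\xi)$-homogeneous $k$-mixture with
\begin{equation}\label{eq:xi}
\xi\le(\tau\beta\delta/n)^{C}\,k^{-1}e^{-ns^2v/4},
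\end{equation}
that $P_{x,\mu}$ is a component of weight at least $\tau$, and that $\aff(P_{x,\mu},P_{c,\mu})\ge\beta$. Then $\dist(\sqrt{P_{x,\mu}},\spn(u))\le\delta$ with probability at least $1-\kappa$.
\end{lemma}

In the proof we divide each sample into two noisier \emph{views}, a device known in statistics as data fission~\cite{LDWR}. With unknown noise the views cannot be made independent given the component. They can be made slightly positively correlated, and this is enough. The cross-moment matrix of any bounded family of features is then essentially positive semidefinite, dominates the contribution of the target, and has rapidly decaying eigenvalues. So we can add one coordinate at a time and keep only the leading eigenvectors, much as in~\cite{LL22,DK24,BBK25}. Components far from $c$ need not be attenuated, because we clip the features. At the end, an explicit contraction turns two copies of the resulting subspace into a subspace for $\sqrt{P_{x,\mu}}$.

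Rough centers come from the distribution already learned on a prefix of the coordinates.

\begin{lemma}\label{lem:center}
Let $0<\mu<1$, and let $p$ be a distribution on $\Omega_{i+1}$ with $p\ge\tau P_{x,\mu}$. Let $\hat p$ be a strictly positive distribution on $\Omega_i$. Suppose that some unit vector $f$ on $\Omega_i$ satisfies
\[
\big\|f-\sqrt{P_{x_{\le i},\mu}}\big\|\le1/8\qquad\text{and}\qquad\E_{y\sim p}\big[f(y_{\le i})^2/\hat p(y_{\le i})\big]\le2 .
\]
Put $\beta=2^{-93}\tau^{10}$. From $\mu$, one sample of $p$, and $i$ conditional probabilities of $\hat p$, we can generate in time $O(i)$ a string $c\in\Omega_{i+1}$ such that $\aff(P_{x,\mu},P_{c,\mu})\ge\beta$ with probability at least $\beta$.
\end{lemma}

The important point is that $\beta$ depends on $\tau$ alone. It does not depend on the quality of the previous center or on the dimension of the previous subspace. We can therefore alternate Lemmas~\ref{lem:local}, \ref{lem:fit} and~\ref{lem:center} for $n$ rounds with no deterioration. Gatmiry, Kelner and Lee~\cite{GKL24} use a related scheme for Gaussians, refreshing warm starts as the noise decreases.

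To make a general mixture homogeneous, we filter the samples by their mutual distances, as is done in~\cite{AK05} for Gaussians of different radii. The filter looks at one set of coordinates and we learn on the rest, so it only changes the weights of the components.

\begin{lemma}\label{lem:filter}
Let $p$ be a $k$-mixture, $I\subset[n]$, $0<\mu<1$ and $L\ge\ln(12k)$. Suppose that $s:=36\sqrt{L/(|I|v)}\le1/2$. From $1+\lceil ke^L\rceil$ samples we can construct a test that depends only on $y_I$ and takes time $O(nke^L)$ to apply. If $P_{x,\mu}$ is a component of weight at least $\tau$, then with probability at least $\tau/2$ over the construction:
\begin{itemize}
\item the test accepts $y\sim p$ with probability at least $\tau/2$;
\item given acceptance, the coordinates outside $I$ follow a $(\mu,s,16e^{-L}/\tau)$-homogeneous $k$-mixture, in which the marginal of $P_{x,\mu}$ has weight at least $\tau/2$.
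\end{itemize}
\end{lemma}

Two effects compete here. Raising $L$ lowers $\xi$, but it widens the window $s$ and so tightens the requirement (\ref{eq:xi}). We win by learning on only a small constant fraction of the coordinates at a time. The subspaces for the separate blocks are then combined by a tensor product.

Finally, Theorem~\ref{thm:list} rests on the fact that a small subspace is close to the square roots of only a few balls.

\begin{lemma}\label{lem:count}
Let $V$ be a space of functions on $\Omega_n$ of dimension at most $D$, where $D\ge1$, and let $0<\mu\le1$. At most $(2D)^{4/\mu^2}$ strings $x$ satisfy $\dist(\sqrt{P_{x,\mu}},V)\le\mu/2$.
\end{lemma}

\section{Proof of Theorem~\ref{thm:main}}

Let $\eta=\eps^2/4$, $\tau=\eta/(2k)$ and $\delta=\eps/8$. Apply Theorem~\ref{thm:span}, and add the constants to the span to get a space $V$. For each $j$ with $w_j\ge\tau$, let $f_j$ be the normalized projection of $\sqrt{P_j}$ on $V$. Then
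\[
\aff(P_j,f_j^2)\ge\langle\sqrt{P_j},f_j\rangle\ge1-\delta^2 .
\]
The other components have total weight at most $\eta/2$, and for them we let $f_j$ be any unit vector of $V$. By (\ref{eq:concave}), the distribution $g=\sum_jw_jf_j^2$ satisfies
\[
\aff(p,g)\ge(1-\eta/2)(1-\delta^2)\ge1-\eta .
\]
Lemma~\ref{lem:fit}(a), with $\kappa=0.01$, now returns $\hat p=u^TXu$ with $\dtv(p,\hat p)\le2\sqrt\eta=\eps$.

For the KL divergence, let $q=(1-\eps)\hat p+\eps2^{-n}$, so that $\dtv(p,q)\le2\eps$. At points where $q<p\le2q$ we have $p\ln(p/q)\le2(p-q)$. At points where $p>2q$ we have $p\le2(p-q)$ and $\ln(p/q)\le n+\ln(1/\eps)$. The other points contribute nothing positive. Hence $\mathrm{KL}(p\,\|\,q)\le4\eps(n+\ln(1/\eps))$, and it suffices to run the algorithm with a polynomially smaller $\eps$. \qed

\section{Proof of Theorem~\ref{thm:span}}

We assume Lemmas~\ref{lem:local}, \ref{lem:center} and~\ref{lem:filter}, which are proved in the next three sections. The first step is to remove the need for a rough center.

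\begin{claim}\label{clm:homog}
There is an absolute constant $C_0$ for which the following holds. Given $k,\mu,s$ and $\tau,\delta\in(0,1/16]$, we can construct a chain $u$ from samples of $p$ in time $\poly(n,k,1/\tau,1/\delta,e^{ns^2v})$. Suppose that $p$ is a $(\mu,s,\xi)$-homogeneous $k$-mixture with
\[
\xi\le(\tau\delta/n)^{C_0}k^{-1}e^{-ns^2v/4},
\]
and that $P_{x,\mu}$ is a component of weight at least $\tau$. Then $\dist(\sqrt{P_{x,\mu}},\spn(u))\le\delta$ with probability at least $0.9$.
\end{claim}

\begin{proof}
Let $\beta=2^{-93}\tau^{10}$, $\kappa=1/(30n)$ and $\mathcal C_1=\{-1,1\}$. For $i=1,\dots,n$, perform the following steps with fresh samples.
\begin{enumerate}
\item For every $c\in\mathcal C_i$, run Lemma~\ref{lem:local} on the first $i$ coordinates. Let $V_i$ be the sum of the resulting spans and the constants. If $i=n$, output a chain for $V_n$.
\item Apply Lemma~\ref{lem:fit}(a) with $\eta=1$ to $V_i$ and the first $i$ coordinates, obtaining $\hat p_i$.
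\item Apply Lemma~\ref{lem:center} to $\hat p_i$ independently $\lceil\beta^{-1}\ln(1/\kappa)\rceil$ times, and let $\mathcal C_{i+1}$ be the list of results.
\end{enumerate}
The size of $\mathcal C_i$ is bounded independently of $i$, and so is the width of the chain for $V_i$. This gives the running time.

Call $\mathcal C_i$ \emph{good} if it contains a string $c$ with $\aff(P_{x_{\le i},\mu},P_{c,\mu})\ge\beta$. The list $\mathcal C_1$ is good. Suppose that $\mathcal C_i$ is good. For $C_0$ large enough, (\ref{eq:xi}) holds in every dimension $i\le n$. So, except with probability $\kappa$, the space $V_i$ is within $\delta$ of $\sqrt{P_{x_{\le i},\mu}}$. The normalized projection $f$ of this vector on $V_i$ is then within $\sqrt2\,\delta\le1/8$ of it. Except with probability $\kappa$, Step 2 gives $\E_p[f^2/\hat p_i]\le2$. Lemma~\ref{lem:center} now applies, and $\mathcal C_{i+1}$ is good except with probability $\kappa$. The total probability of failure is at most $3n\kappa=0.1$.
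\end{proof}

Next we remove the assumption of homogeneity.

\begin{claim}\label{clm:trial}
Given $\mu\in(0,1)$ and $\tau,\delta\in(0,1/16]$, we can construct a chain $u$ from samples of any $k$-mixture in time $\poly(n,k,1/\tau,1/\delta)$. If $P_{x,\mu}$ is a component of weight at least $\tau$, then $\dist(\sqrt{P_{x,\mu}},\spn(u))\le\delta$ with probability at least $1/\poly(n,k,1/\tau,1/\delta)$. Neither polynomial depends on $\mu$.
\end{claim}

\begin{proof}
Let $m=2600$ and $L=C_1\ln(nk/(\tau\delta))$, where $C_1$ is a sufficiently large absolute constant.

Suppose first that $nv<11000L$. Draw one sample $z$ and output $\sqrt{P_{z,\mu}}$. Since $(1+\mu)/2\ge e^{-(1-\mu)}\ge e^{-v}$, we have $z=x$ with probability at least $\tau e^{-nv}\ge\tau e^{-11000L}$.

Now suppose that $nv\ge11000L$, so that $n\ge m$. Divide $[n]$ into $m$ nonempty consecutive blocks of size at most $2n/m$. For a block $B$, apply Lemma~\ref{lem:filter} with $I=[n]\setminus B$. As $|I|\ge n/2$,
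\[
s^2=\frac{1296L}{|I|v}\le\frac{2592}{11000}<\frac14
\qquad\text{and}\qquad
|B|s^2v=1296L\,\frac{|B|}{|I|}\le\frac{5184L}{m}\le2L .
\]
Run Claim~\ref{clm:homog} on the coordinates in $B$ of the accepted samples, with weight parameter $\tau/2$ and accuracy $\delta/m$. This takes polynomial time because $e^{|B|s^2v}\le e^{2L}$. When the construction of the filter succeeds, the hypothesis of the claim follows from
\[
\frac{16e^{-L}}{\tau}\le\Big(\frac{\tau\delta}{2mn}\Big)^{C_0}k^{-1}e^{-L/2},
\]
which holds for $C_1$ large enough.

If the claim needs $N$ accepted samples, we allow at most $20N/\tau$ draws, and return the constants if these do not suffice. When the filter succeeds, Markov's inequality shows that this happens with probability at most $0.1$. So with probability at least $0.8\cdot\tau/2$ we obtain a space $V_B$ within $\delta/m$ of $\sqrt{P_{x_B,\mu}}$.

Treat the blocks independently and output a chain for $\bigotimes_BV_B$. Its width is polynomial because $m$ is a constant. With probability at least $(0.4\tau)^m$ all the blocks succeed. In that case, replacing the factors of $\sqrt{P_{x,\mu}}=\bigotimes_B\sqrt{P_{x_B,\mu}}$ by their projections one at a time shows that the distance is at most $\delta$.
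\end{proof}

It remains to guess the correlation. Repeat Claim~\ref{clm:trial} polynomially many times with accuracy $\delta/2$, and add the spans. This gives a procedure $\mathcal A(\mu)$ that fails with probability at most $1/(200k)$. It uses at most $N_0=\poly(n,k,1/\tau,1/\delta)$ samples, where $N_0$ does not depend on $\mu$. Let
\[
\zeta=\min\Big\{\frac1{200knN_0},\ \frac{\delta^2}{4n}\Big\}.
\]
Take a grid of $O(1/\zeta)$ points in $(0,1)$ that comes within $\zeta$ of every point of $[0,1]$. Run $\mathcal A(\mu)$ for each $\mu$ in the grid, and output the sum of all the spans.

Fix $j$ with $w_j\ge\tau$, and a grid point $\mu$ with $|\mu-\mu_j|\le\zeta$. Let $p'$ be the mixture obtained from $p$ by replacing $P_j$ with $P_{x_j,\mu}$. By (\ref{eq:grid}), the laws of $N_0$ samples from $p$ and from $p'$ are within total variation distance $N_0n\zeta\le1/(200k)$. Hence, even when run on $p$, the procedure $\mathcal A(\mu)$ returns a space within $\delta/2$ of $\sqrt{P_{x_j,\mu}}$, except with probability $1/(100k)$. By (\ref{eq:grid}) again, this space is within $\delta$ of $\sqrt{P_j}$. A union bound over $j$ completes the proof. \qed

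\section{Proof of Lemma~\ref{lem:local}}

Define
\[
\rho=\frac1{\sqrt{(1+\gamma)(1+3\gamma)}},\qquad\nu=\rho\mu,\qquad\mu_0^2=1-(1-s)v,\qquad H=3\sqrt k\,e^{ns^2v/8}.
\]
Since $\mu^2=1-\gamma^2$, we have $\nu^2=(1-\gamma)/(1+3\gamma)$, and therefore
\begin{equation}\label{eq:nu}
\frac{1+3\nu^2}{1-\nu^2}=\frac1\gamma .
\end{equation}

\subsubsection*{Two views of a sample.}
Given a sample $y$, generate $(Y',Y'')\in\Omega_n\times\Omega_n$ independently in each coordinate, with
\[
\Pr[Y_i'=a,\ Y_i''=b\mid y]=\tfrac14\big(1+\rho y_i(a+b)+\rho^2\mu_0^2\,ab\big).
\]
These four numbers sum to $1$. They are clearly nonnegative for $a\ne b$. For $a=b$, the expression in parentheses is at least
\[
1-2\rho+\rho^2\mu^2=(1-\rho)^2-\rho^2\gamma^2\ge0,
\]
because $\mu_0\ge\mu$ and $\rho\le1/(1+\gamma)$. If $y\sim P_j$, then each view has law $P_{x_j,\rho\mu_j}$. In particular, each view of the target has law $P_{x,\nu}$.

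Below, $\lambda_r$ denotes the $r$th largest eigenvalue, and is $0$ if $r$ exceeds the dimension.

\begin{claim}\label{clm:views}
Let $F$ be a vector-valued function of the first $i$ coordinates with $|F|\le K$. Let $M=\E[F(Y')F(Y'')^T]$ for $y\sim p$, and let $\tilde\alpha=\E_{P_{x,\nu}}[F]$. There is a positive semidefinite matrix $M_0$ such that
\[
\|M-M_0\|\le\xi K^2,\qquad M_0\succeq\tau\,\tilde\alpha\tilde\alpha^T,\qquad\lambda_{r+1}(M_0)\le HK^2r^{-3/2}\quad\text{for all }r\ge1.
\]
\end{claim}

\begin{proof}
Let $J$ be the set of $j$ with $|v_j-v|\le sv$. It includes the target. Let $M_j$ be the value of $M$ when $y\sim P_j$, and put $M_0=\sum_{j\in J}w_jM_j$. The first inequality follows from $\|M_j\|\le K^2$.

Fix $j\in J$. Under $P_j$, the pairs $(Y'_h,Y''_h)$ are independent, and each has correlation coefficient
\[
\omega_j=\frac{\rho^2(\mu_0^2-\mu_j^2)}{1-\rho^2\mu_j^2}=\frac{\rho^2\,(v_j-(1-s)v)}{1-\rho^2\mu_j^2}.
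\]
Consequently
\[
0\le\omega_j\le\frac{2sv}{\rho^{-2}-1}=\frac{2s\gamma^2}{4\gamma+3\gamma^2}\le\frac{s\gamma}2 .
\]
For $S\subseteq[i]$, let $\chi_S$ be the product of the bits in $S$, each standardized under $P_{x_j,\rho\mu_j}$. These functions form an orthonormal basis. Moreover $\E[\chi_S(Y')\chi_T(Y'')]$ equals $\omega_j^{|S|}$ if $S=T$, and $0$ otherwise. Writing $F=\sum_SF_{j,S}\chi_S$, we get
\[
M_j=\sum_S\omega_j^{|S|}F_{j,S}F_{j,S}^T,\qquad\sum_S|F_{j,S}|^2\le K^2 .
\]
Every term is positive semidefinite. For the target, the term $S=\emptyset$ is $\tilde\alpha\tilde\alpha^T$. This proves the second inequality.

For the third, note that
\[
\sum_{j\in J}\sum_S\omega_j^{2|S|}\le k(1+s^2v/4)^n\le ke^{ns^2v/4}.
\]
Put $\sigma=(2ke^{ns^2v/4}/r)^{1/2}$. At most $r/2$ pairs $(j,S)$ have $\omega_j^{|S|}>\sigma$, and they contribute a matrix of rank at most $r/2$ to $M_0$. The remaining pairs contribute a positive semidefinite matrix of trace at most $\sigma K^2$. By Weyl's inequality,
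\[
\lambda_{r+1}(M_0)\le\frac{\sigma K^2}{r/2}\le HK^2r^{-3/2}.\qedhere
\]
\end{proof}

\subsubsection*{A subspace for one view.}
Let $q=P_{c,\nu}$, with marginals $q_i$. In this part, norms and distances of functions are taken with respect to $q$. The likelihood ratio $\ell=P_{x,\nu}/q$ is a product $\prod_i\ell_i(y_i)$, and we write $\ell_{\le i}$ for the product of its first $i$ factors.

If $x_i=c_i$, then $\ell_i=1$. Otherwise $\ell_i=(1-\nu c_iy_i)/(1+\nu c_iy_i)$. In that case $\E_q\ell_i=1$, and $\E_q\ell_i^2=1/\gamma$ by (\ref{eq:nu}). The two values of $\ell_i$ are reciprocals, so $\ell_i^2=T\ell_i-1$ for some constant $T$. Taking expectations gives $T=1+1/\gamma$. Hence
\[
\E_q\ell_i^3=\gamma^{-2}+\gamma^{-1}-1\le\gamma^{-3},
\]
where we used $g^3-g^2-g+1=(g-1)^2(g+1)\ge0$ for $g=1/\gamma$. By (\ref{eq:aff}) and the hypothesis on $c$,
\begin{equation}\label{eq:L3}
\|\ell_{\le i}\|_3\le\gamma^{-d_H(x,c)}\le1/\beta\qquad\text{for all }i.
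\end{equation}

Set
\[
\theta=\frac\delta{6n},\qquad r=\bigg\lceil\Big(\frac{2H}{\tau\beta^6\theta^8}\Big)^2\bigg\rceil,\qquad K^2=\frac{2r}{(\beta\theta)^6}.
\]
Then $HK^2r^{-3/2}\le\tau\theta^2$. Also $\tau\theta^2/(2K^2)\ge\tau^3\beta^{18}\theta^{24}/(32H^2)$. So for $C$ large enough, (\ref{eq:xi}) gives $\xi K^2\le\tau\theta^2/2$.

Let $\phi_i:\{-1,1\}\to\R^2$ list an orthonormal basis of $L^2(q_i)$. Starting from $\psi_0=1$, we construct functions $\psi_i$ of the first $i$ coordinates as follows.
\begin{enumerate}
\item Let $\Psi=\psi_{i-1}\otimes\phi_i$ and $F=\Psi\cdot\mathbf 1[\,|\Psi|\le K\,]$.
\item Using fresh samples, compute a symmetric estimate $\widehat M$ of $M=\E[F(Y')F(Y'')^T]$ with $\|\widehat M-M\|\le\tau\theta^2/2$.
\item Let the rows of $R$ be orthonormal eigenvectors for the $r$ largest eigenvalues of $\widehat M$, or all the eigenvectors if there are at most $r$. Set $\psi_i=R\Psi$.
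\end{enumerate}
Each $\psi_i$ is a chain of width at most $r$, and its coordinates are orthonormal in $L^2(q)$. The matrix $M$ is symmetric, has at most $2r$ rows, and is the mean of a matrix with entries bounded by $K^2$. By Hoeffding's inequality, the stated running time suffices for all $n$ estimates to be accurate with probability $1-\kappa$. Assume that they are.

Consider step $i$, and let $\alpha=\E_q[\ell_{\le i}\Psi]$. This is the coefficient vector of the projection of $\ell_{\le i}$ on $\spn(\Psi)$. Let $\tilde\alpha=\E_q[\ell_{\le i}F]$, as in Claim~\ref{clm:views}. Since $\E_q|\Psi|^2\le2r$, the event $Z=\{|\Psi|>K\}$ has $q(Z)\le(\beta\theta)^6$. The inequalities of Bessel and H\"older, together with (\ref{eq:L3}), give
\[
|\alpha-\tilde\alpha|\le\|\ell_{\le i}\mathbf 1_Z\|_2\le\|\ell_{\le i}\|_3\,q(Z)^{1/6}\le\theta .
\]
We have $\|\widehat M-M_0\|\le\tau\theta^2$. So for any unit vector $z$ orthogonal to the rows of $R$,
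\[
\tau\langle z,\tilde\alpha\rangle^2\le z^TM_0z\le\lambda_{r+1}(\widehat M)+\tau\theta^2\le\lambda_{r+1}(M_0)+2\tau\theta^2\le3\tau\theta^2 .
\]
It follows that $\alpha$ is within $(1+\sqrt3)\theta\le3\theta$ of the row space of $R$.

Let $e_i=\dist(\ell_{\le i},\spn(\psi_i))$, so that $e_0=0$. The distance from $\ell_{\le i}$ to $\spn(\Psi)$ is exactly $e_{i-1}\|\ell_i\|_2$. Therefore $e_i\le e_{i-1}\|\ell_i\|_2+3\theta$. Dividing by $\|\ell_{\le i}\|_2\ge1$ and summing over $i$, we find that the unit vector $a=\ell/\|\ell\|_2$ satisfies
\begin{equation}\label{eq:view}
\dist(a,\spn(\psi_n))\le3n\theta=\delta/2 .
\end{equation}

\subsubsection*{From two views to the square root.}
We have $a=\bigotimes_ia_i(x_i)$, where
\[
a_i(c_i)=1,\qquad a_i(-c_i)=\sqrt\gamma\;\frac{1-\nu c_iy_i}{1+\nu c_iy_i}.
\]
These are two known unit vectors of $L^2(q_i)$ with inner product $\sqrt\gamma$. Their tensor squares have inner product $\gamma$. By (\ref{eq:aff}), this is also the inner product of the one-bit vectors $\sqrt{P_{1,\mu}}$ and $\sqrt{P_{-1,\mu}}$. Hence there is a linear map $U_i$ on $L^2(q_i)\otimes L^2(q_i)$ with
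\[
U_i\big(a_i(b)\otimes a_i(b)\big)=\sqrt{P_{b,\mu}}\qquad(b=\pm1),
\]
which is an isometry on the span of these two tensors and zero on its orthogonal complement. It depends only on $c_i$ and $\mu$.

The map $U=\bigotimes_iU_i$ has norm at most $1$ and sends $a\otimes a$ to $\sqrt{P_{x,\mu}}$. Let $\bar a$ be the projection of $a$ on $\spn(\psi_n)$. By (\ref{eq:view}),
\[
\big\|\sqrt{P_{x,\mu}}-U(\bar a\otimes\bar a)\big\|\le\|a\otimes a-\bar a\otimes\bar a\|_2\le2\|a-\bar a\|_2\le\delta .
\]
We output the function $u$ obtained by applying $U$ to each coordinate of $\psi_n\otimes\psi_n$. Its span contains $U(\bar a\otimes\bar a)$. It is a chain of width at most $r^2$: if the $A_i$ are the matrices of $\psi_n$, then the matrices of $u$ are obtained by applying $U_i$ to each entry of $A_i(y_i')\otimes A_i(y_i'')$. \qed

\section{Proof of Lemma~\ref{lem:center}}

The idea is to round the predictions of $\hat p$ along one sample. We first explain how to round a single prediction.

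\begin{claim}\label{clm:round}
Let $\pi$ be a distribution on $\{-1,1\}$, let $b$ be a value with $\pi(b)\ge1/2$, and put $\lambda=(1-\aff(\pi,P_{b,\mu})^2)/2$. Let $c=-b$ with probability $\lambda$, and $c=b$ otherwise. Then for both $x\in\{-1,1\}$,
\[
\E\big[\aff(P_{x,\mu},P_{c,\mu})\big]\ge\aff(\pi,P_{x,\mu})^{18}.
\]
\end{claim}

\begin{proof}
Write $\sigma$ for the left side and $a=\aff(\pi,P_{x,\mu})$. If $x=b$, then $\sigma\ge1-\lambda=(1+a^2)/2\ge a$.

Let $x=-b$. Then $\sigma=\lambda+(1-\lambda)\gamma\ge\max\{\lambda,\gamma\}$. As a function of $\pi(x)$, the affinity $a$ is increasing on $[0,1/2]$. Evaluating it at $1/2$ gives
\[
a^2\le\frac{1+\gamma}2\le\frac{1+\sigma}2 .
\]
If $\sigma\ge1/2$, then $\sigma\ge((1+\sigma)/2)^3\ge a^6$. Here the first inequality holds at $\sigma=1/2$ and at $\sigma=1$, and hence in between by convexity.

If $\sigma<1/2$, then $a^2\le3/4$, and so $a^{16}\le1/9$. The component of $\sqrt\pi$ orthogonal to $\sqrt{P_{b,\mu}}$ has norm $\sqrt{2\lambda}$. Thus $a\le\gamma+\sqrt{2\lambda}\le3\sqrt\sigma$, which gives $\sigma\ge a^2/9\ge a^{18}$.
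\end{proof}

Draw $y\sim p$, and for $h\le i$ let $\pi_h=\hat p(\,\cdot\mid y_{<h})$. Generate $c_1,\dots,c_i$ independently from $\pi_1,\dots,\pi_i$ by Claim~\ref{clm:round}, and let $c_{i+1}$ be a uniform bit. Put $a_h=\aff(\pi_h,P_{x_h,\mu})$. Affinity is multiplicative over coordinates, so
\begin{equation}\label{eq:rounded}
\E\big[\aff(P_{x,\mu},P_{c,\mu})\mid y\big]\ge\frac12\prod_{h\le i}a_h^{18}.
\end{equation}

We now bound this product when $y_{\le i}$ is drawn from $P:=P_{x_{\le i},\mu}$. If $f^2<P/4$ at a point, then $P\le4(f-\sqrt P)^2$ there. So such points have $P$-probability at most $4/64=1/16$. Next, $p\ge\tau P_{x,\mu}$ implies $\E_P[f^2/\hat p]\le2/\tau$. So $f^2/\hat p>16/\tau$ with probability at most $1/8$. Together these give
\[
\Pr_P\big[\hat p/P\ge\tau/64\big]\ge3/4 .
\]
On the other hand, given $y_{<h}$, the conditional mean of $\sqrt{\pi_h(y_h)/P_{x_h,\mu}(y_h)}$ is $a_h$. Thus
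\[
\frac{\sqrt{\hat p(y_{\le i})/P(y_{\le i})}}{\prod_{h\le i}a_h}
\]
is the last term of a nonnegative martingale with mean $1$. It is at most $4$ with probability at least $3/4$. Hence $\prod_ha_h\ge\sqrt\tau/32$ with probability at least $1/2$ under $P$, and therefore with probability at least $\tau/2$ under $p$.

By (\ref{eq:rounded}),
\[
\E\big[\aff(P_{x,\mu},P_{c,\mu})\big]\ge\frac\tau4\Big(\frac{\sqrt\tau}{32}\Big)^{18}=2\beta .
\]
A random variable in $[0,1]$ with mean at least $2\beta$ is at least $\beta$ with probability at least $\beta$. \qed

\section{Proof of Lemma~\ref{lem:filter}}

Number the components so that the target is $P_1$, and thus $v_1=v$. Let $t=s/6\le1/12$ and $N=\lceil ke^L\rceil$. Define
\[
\Delta(y,z)=\frac1{|I|}\sum_{i\in I}(y_i-z_i)^2 .
\]
Draw samples $z_0,z_1,\dots,z_N$. The test accepts $y$ if both of the following hold:
\begin{enumerate}
\item[(T1)] $2v(1-t)\le\Delta(y,z_0)\le2v(1+t)$;
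\item[(T2)] $\Delta(y,z_h)\ge2v(1-5t)$ for every $h\ge1$ such that $\Delta(z_h,z_0)\ge2v(1-3t)$.
\end{enumerate}
Condition (T1) excludes components that are too noisy. Condition (T2) excludes those that are not noisy enough, whose samples lie too close to one another. With probability at least $\tau$ the sample $z_0$ comes from the target, and we condition on this event.

For independent $y\sim P_j$ and $z\sim P_l$, let $\Delta_{jl}=\E\,\Delta(y,z)$. Then $\Delta_{jl}\ge v_j+v_l$ and $\Delta_{jj}=2v_j$. Call the pair \emph{typical} if
\[
|\Delta(y,z)-\Delta_{jl}|\le t\max\{\Delta_{jl},v\}.
\]
The quantity $|I|\Delta(y,z)/4$ is a sum of independent Bernoulli variables. By the Chernoff bound, a pair is atypical with probability at most $2\exp(-|I|vt^2/12)=2e^{-3L}$. Let $\mathcal T$ be the event that the $2N+1$ pairs $(y,z_0)$, $(y,z_h)$ and $(z_h,z_0)$ are all typical. Whichever components the samples come from, $\mathcal T$ fails with probability at most $6Ne^{-3L}\le e^{-L}$. Since $\Delta_{1l}\ge v$, a typical pair that includes a sample of the target has relative error at most $t$.

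Suppose that $\mathcal T$ holds and $y$ comes from the target. Then (T1) holds, because $\Delta_{11}=2v$. If $z_h$ comes from $P_l$ and $\Delta(z_h,z_0)\ge2v(1-3t)$, then $\Delta_{1l}\ge2v(1-4t)$. It follows that $\Delta(y,z_h)\ge2v(1-5t)$. So $y$ is accepted.

Suppose instead that $\mathcal T$ holds, that $y$ comes from $P_l$ and is accepted, and that some $z_h$ with $h\ge1$ also comes from $P_l$. By (T1),
\[
2v(1-2t)\le\Delta_{1l}\le2v(1+3t).
\]
The upper bound gives $v_l\le v(1+6t)$. The lower bound gives $\Delta(z_h,z_0)\ge2v(1-3t)$, so (T2) applies to $z_h$. If $v_l\le v$, this yields
\[
2v(1-5t)\le\Delta(y,z_h)\le2v_l+2tv,
\]
that is, $v_l\ge v(1-6t)$. In all cases $|v_l-v|\le sv$.

The probability that none of $z_1,\dots,z_N$ comes from the component of $y$ is
\[
\sum_lw_l(1-w_l)^N\le k/N\le e^{-L}.
\]
Let $b_l$ be the probability that the constructed test accepts a sample of $P_l$, and let $J$ be the set of $l$ with $|v_l-v|\le sv$. We have shown that
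\[
\E[1-b_1]\le e^{-L},\qquad\E\Big[\sum_{l\notin J}w_lb_l\Big]\le2e^{-L}.
\]
By Markov's inequality, with probability at least $1/2$ we have both $b_1\ge1/2$ and $\sum_{l\notin J}w_lb_l\le8e^{-L}$. The acceptance probability $\sum_lw_lb_l$ is then at least $\tau/2$.

Within each component, the coordinates outside $I$ are independent of the test. Given acceptance, they therefore follow the same components as before, with weights proportional to $w_lb_l$. The target has weight at least $\tau/2$, and the components outside $J$ have total weight at most $16e^{-L}/\tau$. \qed

\section{Proof of Theorem~\ref{thm:list}}

\begin{proof}[Proof of Lemma~\ref{lem:count}]
Let $\mathcal X$ be the set of strings in question, and suppose that $N=|\mathcal X|\ge1$. For a positive semidefinite matrix $G$ of trace $1$, let $\mathrm S(G)$ be the Shannon entropy of its eigenvalues, in nats. This is the von Neumann entropy, which is a concave function of $G$. We estimate it in two ways for the normalized Gram matrix
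\[
G(x,x')=\frac1N\big\langle\sqrt{P_{x,\mu}},\sqrt{P_{x',\mu}}\big\rangle=\frac1N\gamma^{d_H(x,x')}\qquad(x,x'\in\mathcal X).
\]

The nonzero eigenvalues of $G$ are those of $\frac1N\sum_{x\in\mathcal X}\sqrt{P_{x,\mu}}\sqrt{P_{x,\mu}}^{\,T}$. The compression of this operator to $V$ has trace at least $1-\mu^2/4$. So the $D$ largest eigenvalues sum to at least $1-\mu^2/4$, and
\[
\mathrm S(G)\le\ln2+\ln D+\frac{\mu^2}4\ln N .
\]

For the lower bound, let $T\subseteq[n]$ contain each coordinate independently with probability $1-\gamma$. Put $G_T(x,x')=\frac1N\mathbf 1[x_T=x'_T]$, so that $G=\E\,G_T$. Let $X$ be uniform on $\mathcal X$. The nonzero eigenvalues of $G_T$ are the probabilities of the values of $X_T$. Write $\mathrm H$ for Shannon entropy. Concavity and the chain rule, used as in Shearer's inequality, give
\[
\mathrm S(G)\ge\E_T\,\mathrm H(X_T)\ge\E_T\sum_{i\in T}\mathrm H(X_i\mid X_{<i})=(1-\gamma)\ln N\ge\frac{\mu^2}2\ln N .
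\]
Comparing the two bounds, we get $\frac{\mu^2}4\ln N\le\ln(2D)$.
\end{proof}

We now find the list by the branch-and-prune method of~\cite{DRWY12}. Apply Theorem~\ref{thm:span} with $\tau=\eps/16$ and $\delta=\mu/16$. This gives a chain $u=A_n\cdots A_1$ of width $D=\poly(n,k,1/\eps,1/\mu)$. Let $V_i$ be the span of the chain $A_i\cdots A_1$, which has dimension at most $D$. For each $\mu'$ in a grid of spacing at most $\mu^2/(16n)$ in $[\mu,1]$, define
\[
\mathcal L_i(\mu')=\big\{x\in\Omega_i:\ \dist(\sqrt{P_{x,\mu'}},V_i)\le\mu/2\big\}.
\]
By Lemma~\ref{lem:count}, each of these sets has at most $(2D)^{4/\mu^2}$ elements.

Since $V_i\subseteq V_{i-1}\otimes\R^{\{-1,1\}}$, every string of $\mathcal L_i(\mu')$ extends a string of $\mathcal L_{i-1}(\mu')$. Membership can be tested in polynomial time. So we can compute the sets one after another within the claimed time bound. We output the union of the sets $\mathcal L_n(\mu')$. If $w_j\ge\eps$ and $\mu_j\ge\mu$, let $\mu'$ be the grid point nearest to $\mu_j$. By (\ref{eq:grid}),
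\[
\dist\big(\sqrt{P_{x_j,\mu'}},V_n\big)\le\mu/16+\mu/4\le\mu/2,
\]
and so $x_j$ is on the list.

For the second part, let $\eta=\eps^2/4$ and compute the list with $\eta/(2k)$ in place of $\eps$. Let $\mathcal G$ consist of the uniform distribution and all balls whose center is on the list and whose correlation lies in a grid of spacing at most $\eta/n$ in $[0,1]$. By (\ref{eq:grid}), each component of weight at least $\eta/(2k)$ has affinity at least $1-\eta/2$ with a member of $\mathcal G$. By (\ref{eq:concave}), some $g\in\mathrm{conv}\,\mathcal G$ has $\aff(p,g)\ge1-\eta$. Lemma~\ref{lem:fit}(b), with $\kappa=0.01$, returns a mixture of members of $\mathcal G$ within distance $\eps$ of $p$. \qed

\appendix

\section{Proof of Lemma~\ref{lem:fit}}\label{app:fit}

In case (a), make the chain $u$ orthonormal, and let $Q$ be the average of the squares of its coordinates. In case (b), let $Q$ be the average of the list. In both cases $Q$ is a strictly positive member of $\mathrm{conv}\,\mathcal G$, and $g\le DQ$ for all $g\in\mathcal G$. Put
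\[
\eta'=\eta/10,\qquad\Lambda=D/\eta',\qquad\alpha=\eta'/\Lambda^2 .
\]
Start from $\hat p=Q$ and repeat the following round.
\begin{enumerate}
\item With fresh samples, estimate $\E_p[g/\hat p]$ to within $\eta'$ for all $g\in\mathcal G$ at once, and find $g$ with the largest estimate. In case (a), this is done by estimating $\E_p[uu^T/\hat p]$ in operator norm and taking a top eigenvector.
\item If the largest estimate is at most $1+9\eta'$, stop. Otherwise let $h=(1-\eta')g+\eta'Q$, and replace $\hat p$ by $(1-\alpha)\hat p+\alpha h$.
\end{enumerate}
Throughout, $\eta'Q\le\hat p\le DQ$. So the random variables being averaged are bounded by $\Lambda$, and Hoeffding's inequality bounds the cost of a round by a polynomial. In case (a), $\hat p$ always has the form $u^TXu$.

Assume that all estimates are accurate. In a round that does not stop,
\[
\E_p[h/\hat p]\ge(1-\eta')(1+8\eta')\ge1+6\eta' .
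\]
We have $|h/\hat p-1|\le\Lambda$, and $\ln(1+z)\ge z-z^2$ for $|z|\le1/2$. Hence the potential $\E_p\ln(\hat p/Q)$ increases by at least
\[
6\alpha\eta'-\alpha^2\Lambda^2=5\alpha\eta' .
\]
The potential starts at $0$ and never exceeds $\ln D$. So the algorithm stops within $1+\ln D/(5\alpha\eta')$ rounds. We impose this as a limit on the number of rounds, and take a union bound over them. On stopping, (i) holds for $\mathcal G$, and by linearity for its convex hull.

For (ii), let $f=\sqrt{pg/\hat p}$. By (i), $\|f\|^2\le1+\eta$. Also $\langle f,\sqrt{\hat p}\rangle=\aff(p,g)\ge1-\eta$. Therefore $\|f-\sqrt{\hat p}\|^2\le3\eta$. Two applications of Cauchy--Schwarz give
\[
\|p-\hat p\|_1\le\|p-\sqrt{pg}\|_1+\|\sqrt{pg}-\hat p\|_1\le\|\sqrt p-\sqrt g\|+\|f-\sqrt{\hat p}\|\le\sqrt{2\eta}+\sqrt{3\eta}\le4\sqrt\eta .
\]
Thus $\dtv(p,\hat p)\le2\sqrt\eta$. \qed

\section{Proof of Proposition~\ref{prop:hard}}

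Given a sample $z$, form $y$ by independently resetting each bit to $+1$ with probability $1/2$. Let $p$ be the law of $y$. If $z$ is uniform, then $p$ equals $p_0:=P_{(1,\dots,1),1/2}$.

In the other case, the bits of $y$ outside $S$ have mean $1/2$ and are independent of each other and of $y_S$. Thus $p$ belongs to the model of~\cite{LZ17} with $k=2^t$. Indeed, take the population to be the strings that equal $+1$ outside $S$, weighted by the law of $y_S$. Take $\mu^{(i)}=1$ for $i\in S$ and $\mu^{(i)}=1/2$ for $i\notin S$.

Since $\E[2y_i-1\mid z]=z_i$, the function $\prod_{i\in S}(2y_i-1)$ has mean $1/2$ under this $p$, and mean $0$ under $p_0$. Its absolute value is at most $3^t$. Therefore $\dtv(p,p_0)\ge3^{-t}/4$.

Run the supposed learner with $\eps=3^{-t}/16$, and let $Z=\{y:\hat p(y)>p_0(y)\}$. If $z$ is uniform, then $p(Z)-p_0(Z)=0$. Otherwise, when the learner succeeds,
\[
p(Z)-p_0(Z)\ge\dtv(\hat p,p_0)-\eps\ge\dtv(p,p_0)-2\eps\ge3^{-t}/8 .
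\]
Membership in $Z$ can be tested by evaluating $\hat p$. So $O(9^t)$ fresh samples from $p$, and as many from $p_0$, distinguish the two cases. \qed

\end{document}
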